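# Critical well-posedness of the Muskat problem with surface tension: $H^{3/2}$ graphs and Reifenberg flat interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional two-phase Muskat problem with surface tension and arbitrary viscosities is locally well-posed for all data in the critical space $H^{3/2}(\mathbb R)$, with no bound on the slope. We deduce this from a theorem valid in every dimension: each sufficiently Reifenberg flat interface in a horizontal slab has a unique evolution, which is instantly real analytic. Such an interface may have small corners or be non-rectifiable.

## 1. Introduction

Let $n=d+1\ge2$. The fluid $-$ occupies an open set $\Omega(t)\subset\mathbb R^n$ and the fluid $+$ its exterior. The interface $\Gamma(t)=\partial\Omega(t)$ has outer normal $\nu$, second fundamental form $\mathrm{II}$, mean curvature $H=\operatorname{div}\nu$ and normal velocity $U$. In the notation of [Ma], put
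$$a_\pm=k/\mu_\pm,\qquad \Theta=g(\rho_--\rho_+)+(\mu_--\mu_+)V/k .$$
In the frame moving with the far-field velocity $Ve_n$, the Muskat problem for the reduced pressure $q$ is
$$\Delta q=0\ \text{ off }\Gamma,\qquad q_--q_+=\sigma H+\Theta x_n,\quad U=-a_\pm\partial_\nu q_\pm\ \text{ on }\Gamma. \tag{1}$$
At infinity we require only
$$\int_{B_R\setminus\Gamma}|\nabla q|^2=O(R^{n-1/2})\qquad(R\to\infty). \tag{2}$$
The constants $\sigma,a_\pm>0$ and $\Theta\in\mathbb R$ are arbitrary. Rescaling $t$, $q$ and $\Theta$, we assume $\sigma=1$ and $1/a_++1/a_-=1$. For $\Theta=0$ the problem is invariant under $(t,x)\mapsto(\lambda^3t,\lambda x)$. Thus $H^{1+d/2}$, $C^1$ and the Zygmund class $B^1_{\infty,\infty}$ are critical spaces for graphs.

### Previous results

For general viscosities, Matioc [Ma, Theorem 1.1] proved well-posedness and analyticity for graphs in $H^s(\mathbb R)$, $2<s<3$. H. Q. Nguyen [Ng] reached all subcritical spaces $H^s(\mathbb R^d)$, $s>1+d/2$. A.-V. and B.-V. Matioc [MM] treated subcritical $L^p$-based spaces.

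The result closest to the critical scale that I know is due to Chen, Hu and Q.-H. Nguyen [CHN2]. They treat $H^1$ graphs whose gradient has modulus of continuity $|\log r|^{-\varkappa}$, $\varkappa>1$. They remark that their method does not appear to close in the Lipschitz class.

For equal viscosities in two dimensions, [CHN1] treats Lipschitz graphs that are close to smooth ones in the Lipschitz norm. In the same setting, Lazar [La] obtains global solutions for $H^{5/2}$ data under a smallness condition on the $\dot H^{3/2}$ norm that depends on the slope. Self-similar one-phase solutions from nearly flat corners and cones are constructed in [AP, WY]. Well-posedness in $H^{3/2}(\mathbb R)$ is known for equal viscosities without surface tension [AN].

### New results

Let $d_\Omega$ be the signed distance to $\partial\Omega\neq\emptyset$, negative inside, and put $D(\Omega,\Omega')=\sup|d_\Omega-d_{\Omega'}|$. We call $\Omega$ **$\varepsilon$-flat at scale $r$** if for each $x\in\partial\Omega$ there is a unit vector $e$ such that, for $y\in B_r(x)$,
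$$(y-x)\cdot e<-\varepsilon r\ \Rightarrow\ y\in\Omega,\qquad (y-x)\cdot e>\varepsilon r\ \Rightarrow\ y\notin\overline\Omega. \tag{3}$$

A **smooth solution** on a time interval is a $D$-continuous family $\Omega(t)$ satisfying (1) and (2), with $q(t)$ of class $C^1$ up to $\Gamma(t)$ from each side, which is uniformly smooth on compact subintervals. This means that on each such subinterval, in neighbourhoods of a fixed size of the points of the space-time interface, $\Omega(t)$ is a rotated subgraph of a function of $(t,y')$ each of whose derivatives is uniformly bounded.

**Theorem A.** Fix $\vartheta\in(0,1)$. There are $\varepsilon_0>0$ and $C_0\ge3$, depending only on $n,a_\pm,\vartheta$, with the following property. Let $0<\varepsilon\le\varepsilon_0$ and assume one of:

* **(L)** $\Omega_0$ is $\varepsilon$-flat at all scales $r\le r_0$, and $\Gamma_0=\partial\Omega_0\subset\{|x_n|\le M\}$.
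* **(G)** $\Theta=0$ and $\Omega_0$ is $\varepsilon$-flat at all scales. In this case put $r_0=\infty$.

Then there is a smooth solution on $(0,T)$ with properties (a)–(c) below. In case (L), $T>0$ depends only on $\varepsilon,r_0,M,\Theta,n,a_\pm,\vartheta$. In case (G), $T=\infty$.

**(a)** The space-time interface is real analytic, $\Omega(t)$ is $C_0\varepsilon$-flat at all scales $r\le r_0/2$, and
$$D(\Omega(t),\Omega_0)\le C_0\varepsilon t^{1/3},\qquad |\mathrm{II}|\le C_0\varepsilon t^{-1/3},\qquad|\nabla^k\mathrm{II}|\le C_kt^{-(k+1)/3}\quad(k\ge1).$$

**(b)** Let $\tilde\Omega$ be a smooth solution on $(0,\tilde T)$ with $D(\tilde\Omega(t),\Omega_0)\to0$ as $t\downarrow0$. Suppose there are $r_1>0$ and $s_k\downarrow0$ such that each $\tilde\Omega(s_k)$ is $C_0\varepsilon_0$-flat at all scales $r\le r_1$. Then $\tilde\Omega=\Omega$ on their common interval.

**(c)** If $\Omega_0'$ satisfies the same hypothesis as $\Omega_0$ and $D_0=D(\Omega_0,\Omega_0')$, then
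$$D(\Omega(t),\Omega'(t))\le C_0\big(D_0+D_0^{\vartheta}\,t^{(1-\vartheta)/3}\big).$$

The data include bubbles, small corners, and flat von Koch snowflakes, whose Hausdorff dimension exceeds $d$. By uniqueness, every cone satisfying (G) evolves self-similarly.

**Theorem B.** There is $\varepsilon_1=\varepsilon_1(n,a_\pm)>0$ with the following property. Let $f_0:\mathbb R^d\to\mathbb R$ be bounded and continuous, and suppose that for some $\varepsilon\le\varepsilon_1$ and $r_0>0$,
$$|f_0(x+z)-2f_0(x)+f_0(x-z)|\le\varepsilon|z|\qquad(x\in\mathbb R^d,\ |z|\le r_0). \tag{4}$$
Then Theorem A applies to the subgraph of $f_0$. For small $t>0$ the solution is the subgraph of a real analytic function $f(t,\cdot)$, and $f(t)\to f_0$ uniformly. If $\nabla f_0$ is bounded and uniformly continuous, the convergence is in $C^1$.

For $f_0$ in the closure of $C_b^\infty$ in $B^1_{\infty,\infty}$, condition (4) holds for every $\varepsilon>0$ with a suitable $r_0$. So Theorem B covers arbitrarily large data in $H^{1+d/2}$, in $BUC^1$, and in $B^{1+d/p}_{p,q}$ for $1\le p\le\infty$, $q<\infty$.

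**Theorem C.** Let $n=2$. Every $f_0\in H^{3/2}(\mathbb R)$ is the initial value of a solution $f\in C([0,T];H^{3/2}(\mathbb R))$ that is smooth and real analytic for $t>0$. It is the only solution in $C([0,T];H^{3/2})$ that is smooth for $t>0$. The time $T$ can be chosen uniformly on a neighbourhood of $f_0$, and on that neighbourhood the map $f_0\mapsto f\in C([0,T];H^{3/2})$ is continuous.

If $\Theta=0$ and $\|f_0\|_{\dot H^{3/2}}<c(a_\pm)$, the solution is global and $\|f(t)\|_{\dot H^{3/2}}\le C\|f_0\|_{\dot H^{3/2}}$.

Theorem C extends the well-posedness in [Ma, Theorem 1.1] to the critical endpoint. Theorem B removes the logarithmic hypothesis of [CHN2], and also the boundedness of the slope. We do not treat rigid boundaries, the one-phase problem, or $\sigma=0$.

**Method.** At time $t\approx\ell^3$ we write the interface as a normal graph over a mollification of $\Gamma_0$ at scale $\ell$. We show that the map carrying the rescaled height from scale $\ell$ to scale $\Lambda\ell$ is a contraction for large $\Lambda$. The solution is the unique orbit of these maps that comes from scale zero.

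Smooth approximation at every scale was used by Hershkovits [He] for mean curvature flow of Reifenberg sets. Our flow is nonlocal and of third order, so no comparison principle is available. Analyticity comes from the parameter trick of [An, ES], used for rough data in [KL].

### Conventions

Until Section 5, $C$ depends only on $n$ and $a_\pm$. We write $\alpha=1/2$, $\langle z\rangle=1+|z|$ and $Z_R=\{|y'|<R,\ |y_n|<R\}$. For a closed set $\Sigma$ and $x\in\Sigma$ we use the Jones-type number
$$\beta_\Sigma(x,r)=r^{-1}\min_{|e|=1}\ \sup_{y\in\Sigma\cap B_r(x)}|(y-x)\cdot e| .$$
We use three elementary facts.

* **(F1)** If $\Omega$ is $\varepsilon$-flat at scale $r$ with $\varepsilon$ small, then (3) holds at $x$, for some $e$, with $\beta_{\partial\Omega}(x,r)\le\varepsilon$ in place of $\varepsilon$. Indeed, the two caps outside the optimal slab are connected and miss $\partial\Omega$, and each phase fills almost half of the ball.
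* **(F2)** If $\Omega$ is $\varepsilon$-flat at scale $2r$, then $\Omega'$ is $(2\varepsilon+2D(\Omega,\Omega')/r)$-flat at scale $r$.
* **(F3)** If $\partial\Omega$ and $\partial\Omega'$ are within Hausdorff distance $r$, and $\Omega\triangle\Omega'$ lies within distance $r$ of $\partial\Omega$, then $D(\Omega,\Omega')\le3r$.

## 2. The transmission problem

An open set $G$ with boundary $\Sigma$ is an **$\eta$-reference set** if the following hold.

* **(R1)** Each $x\in\Sigma$ is the origin of Euclidean coordinates in which $G\cap Z_{1/\eta}$ is the subgraph of a function $u$ with $\|u\|_{C^8(B_{1/\eta})}\le\eta$. We call such coordinates a *chart* at $x$.
* **(R2)** For each $m\ge1$, we have $\sup_{x\in\Sigma}\beta_\Sigma(x,2^k)\le\eta$ for all but at most $\eta m$ of the integers $k\in\{1,\dots,m\}$.

In Sections 2 and 3, $G$ is such a set and $\eta$ is small. Put $a=a_-$ in $G$ and $a=a_+$ outside $G$.

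For a function $g$ on $\Sigma$, let $|g|_{s,x}$ be its $C^s$ norm on $\Sigma\cap B_2(x)$, computed in a chart at $x$. Different charts give uniformly equivalent norms. Put $\|g\|_s=\sup_x|g|_{s,x}$, and define the **envelope**
$$[g]_s(z)=\sup_{x\in\Sigma}\langle z-x\rangle^{-3/4}|g|_{s,x},\qquad z\in\mathbb R^n .$$
Envelopes satisfy $W(z)\le\langle z-z'\rangle^{3/4}W(z')$. For any $W$ with this property, the bound $|g|_{s,x}\le W(x)$ on $\Sigma$ implies $[g]_s\le W$ on $\mathbb R^n$. We use this without comment. An inequality between envelopes implies the same inequality between the norms $\|\cdot\|_s$. The same notation is used on $\mathbb R^d$.

For a vector field $F$, let $|F|_x$ be the sum of its $C^\alpha$ norms on the two sides of $\Sigma$ in $B_2(x)$, and define $\|F\|$ and $[F]$ likewise.

We use the classical Schauder estimate for transmission problems [LU, CF]. Suppose $\operatorname{div}(A\nabla w+F)=0$ in $B_4(x)$, where $A$ is uniformly elliptic and $A,F$ are $C^\alpha$ on each side of the smooth graph $\Sigma$. Then, with $C$ depending also on the bounds for $A$,
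$$|\nabla w|_x\le C\big(\|\nabla w\|_{L^2(B_4(x))}+\|F\|_{C^\alpha(B_4(x)\cap G)}+\|F\|_{C^\alpha(B_4(x)\setminus\overline G)}\big). \tag{5}$$

**Lemma 1.** Let $\gamma=1/16$. For small $\eta$ the following hold.

(i) A $1$-separated subset of $\Sigma$ has at most $CR^{d+\gamma}$ points in any ball of radius $R\ge1$. This uses only (R2).

(ii) Let $A$ be symmetric and measurable, with $\frac12\min a_\pm\le A\le2\max a_\pm$, and $A=aI$ where $|d_G|>1$. If $x\in\Sigma$, $\operatorname{div}(A\nabla w)=0$ in $B_R(x)$ and $1\le r\le R$, then
$$\operatorname{avg}_{B_r(x)}|\nabla w|^2\le CR^\gamma\operatorname{avg}_{B_R(x)}|\nabla w|^2 .$$

*Proof.* We first claim that there is $C_*$ such that each $p\ge4$ has a $\tau>0$ with the following property. If $A$ is elliptic as above and equals $a_+I$ or $a_-I$ on each cap $B_{1/2}\cap\{\pm y_n>\tau\}$, then solutions in $B_1$ satisfy
$$\operatorname{avg}_{B_{1/p}}|\nabla w|^2\le C_*\operatorname{avg}_{B_1}|\nabla w|^2.$$
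To see this, take normalized solutions with $\tau\to0$. A subsequence converges weakly in $H^1(B_{1/2})$, and by Caccioppoli's inequality strongly in $H^1(B_{1/4})$, to a solution with a flat interface. By (5), the gradient of the limit is bounded by $C$ in $B_{1/4}$. The claim follows by contradiction.

Fix a large power of two $p$ with $C_*\le p^{\gamma/2}$, and let $\eta\le\min(\tau/2,1/p)$. The claim applies at each scale $p^i\ge2/\tau$ that is not exceptional in (R2). At the other scales, the average grows by at most a factor $p^n$. There are at most $\eta m\log_2p+C$ such scales with $i\le m$. For small $\eta$, the product of all factors up to scale $p^m$ is therefore at most $Cp^{m\gamma}$. This proves (ii).

For (i), the set $\Sigma\cap B_r(x)$ is covered by $Cp^d$ balls of radius $r/p$ centred on $\Sigma$ if the scale $r$ is not exceptional, and by $Cp^n$ such balls in any case. We may assume $C\le p^{\gamma/2}$, and we multiply these numbers in the same way. ∎

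Letting $R\to\infty$ in (ii) shows that an entire solution satisfying (2) is constant.

**Lemma 2.** Suppose $\|F\|<\infty$ and $F=0$ where $|d_G|>1/2$. Then $\operatorname{div}(a\nabla w+F)=0$ has a solution $w\in H^1_{\rm loc}$ satisfying (2), unique up to constants. The field $\mathcal TF=\nabla w$ satisfies $[\mathcal TF]\le C[F]$. If $x\in\Sigma$ and $F=0$ on $B_R(x)$ with $R\ge4$, then
$$|\mathcal TF|_x\le CR^{-1/8}[F](x). \tag{6}$$

*Proof.* Let $y$ run over a maximal $1$-separated subset of $\Sigma$. Cut $F$ into disjointly supported pieces $F_y$, supported in $B_2(y)$. Let $w_y$ be the finite-energy solution with datum $F_y$. We claim that
$$\|\nabla w_y\|_{L^2(B_4(x))}\le C\langle x-y\rangle^{\gamma-n}\|F_y\|_2 . \tag{7}$$

It suffices to consider $r=|x-y|\ge16$. Let $v$ be the finite-energy solution for a datum $F'\in L^2$ supported in $B_{r/2}(x)$. By symmetry and Lemma 1(ii) in $B_{r/2}(y)$,
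$$\Big|\int\nabla w_y\cdot F'\Big|=\Big|\int F_y\cdot\nabla v\Big|\le Cr^{(\gamma-n)/2}\|F_y\|_2\|F'\|_2 .$$
This bounds $\nabla w_y$ in $L^2(B_{r/2}(x))$. A second application of Lemma 1(ii), now in $B_{r/2}(x)$, gives (7).

We have $\|F_y\|_2\le C\langle x-y\rangle^{3/4}[F](x)$. By Lemma 1(i), the sum of (7) over the shell $2^k\le\langle x-y\rangle<2^{k+1}$ is at most
$$C2^{k(2\gamma-1/4)}[F](x)=C2^{-k/8}[F](x).$$
Hence $\nabla w=\sum_y\nabla w_y$ converges near $\Sigma$, and (5) gives both estimates.

To check convergence in $L^2_{\rm loc}$ and (2), note that the sum over the $k$-th shell has energy at most $C2^{k(d+\gamma)}\|F\|^2$. If $2^k\ge8R\ge8$, Lemma 1(ii) bounds its average energy on $B_R(x)$ by $C2^{k(2\gamma-1)}\|F\|^2$. Summing the $L^2$ norms gives $\operatorname{avg}_{B_R(x)}|\nabla w|^2\le CR^{2\gamma-1}\|F\|^2$. Uniqueness was noted above. ∎

## 3. The flow near a reference set

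### 3.1. Normal graphs

Let $\pi$ be the nearest-point projection onto $\Sigma$. Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and put $\mathcal Eg=\zeta(d_G)\,g\circ\pi$. For $\|h\|_{3+\alpha}<c_0$, with $c_0$ small, define
$$\Phi_h=\mathrm{id}+\mathcal E(h\nu),\qquad \mathcal M_h=\det(D\Phi_h)D\Phi_h^{-1}D\Phi_h^{-T},\qquad \xi_h=D\Phi_h^{-T}\nu .$$
For real $h$ we call $G^h=\Phi_h(G)$ the **normal graph** of height $h$. If $\nu_h$ is its normal, then $\xi_h=\nu_h/(\nu\cdot\nu_h)$, because $D\Phi_h\nu=\nu$ on $\Sigma$.

Consider the pressure for $G^h$ with jump $g\circ\Phi_h^{-1}$. It pulls back to $1_G\mathcal Eg+w$, where $P=1_G\nabla\mathcal Eg+\nabla w$ satisfies $\operatorname{div}(a\mathcal M_hP)=0$. By Lemma 1(ii), it is unique up to constants under (2). We obtain it by solving
$$P=1_G\nabla\mathcal Eg+\mathcal T\big(a1_G\nabla\mathcal Eg+a(\mathcal M_h-I)P\big)$$
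with a Neumann series. By Lemma 2 this also works for complex $h$.

Define $N(h)g=a_-\,\xi_h\cdot D\Phi_h^{-T}P$, taking the trace from $G$. Then $N(h)$ is holomorphic in $h$. Lemma 2 and the Schwarz lemma give
$$[N(h)g]_\alpha\le C[g]_{1+\alpha},\qquad[(N(h)-N(0))g]_\alpha\le C\|h\|_{3+\alpha}[g]_{1+\alpha}. \tag{8}$$

Let $H(h)$ be the mean curvature of the normal graph. Problem (1)–(2), with $\theta$ in place of $\Theta$, is equivalent to
$$\partial_th=\mathcal F(h):=-N(h)\big(H(h)+\theta(x_n+h\nu_n)\big). \tag{9}$$
Here $x_n$ is always the original vertical coordinate.

Put $\mathcal L=-N(0)\Delta_\Sigma$ and $Q=\mathcal F+\mathcal L$, so that
$$Q(h)=-N(h)\big(H(h)+\Delta_\Sigma h+\theta(x_n+h\nu_n)\big)+(N(h)-N(0))\Delta_\Sigma h .$$
Put $b=[\mathrm{II}_\Sigma]_2+[\theta x_n]_{1+\alpha}$ and $\bar b=|\theta|+\sup b$, and assume $\bar b\le1$. The operator $H(h)$ is local, and it is bounded and holomorphic from the $c_0$-ball of $C^{3+\alpha}$ to $C^{1+\alpha}$. Its first-order expansion is $H_\Sigma-\Delta_\Sigma h-|\mathrm{II}_\Sigma|^2h$. For $\|h\|_{3+\alpha}\le c_0/2$, (8) and Cauchy's estimates therefore give
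$$[Q(h)]_\alpha\le Cb+C(\bar b+\|h\|_{3+\alpha})[h]_{3+\alpha},\qquad\|DQ(h)\|_{C^{3+\alpha}\to C^\alpha}\le C(\bar b+\|h\|_{3+\alpha}). \tag{10}$$

Let $X_T$ and $Y_T$ be the spaces of functions in $C([0,T];C_b)$ that are bounded in $C^{3+\alpha}$ and $C^\alpha$ respectively, with the corresponding supremum norms. Everything above also holds for $\alpha=1/4$. By interpolation, elements of $X_T$ are continuous in time with values in $C^{3+1/4}$. Hence $\mathcal L$, $\mathcal F$ and $Q$ map a small ball of $X_T$ into $Y_T$. These maps are holomorphic, since they are bounded and holomorphic after each point evaluation.

### 3.2. The linear equation

On bounded functions on $\mathbb R^d$ we use
$$|D|g=c_d\,\mathrm{PV}\!\int(g-g(\cdot-z))|z|^{-d-1}dz,\qquad |D|^3=-|D|\Delta.$$
Functions supported in a chart are identified with functions on $\mathbb R^d$.

Let $L\ge16$ and $\eta\le L^{-5}$. An *$L$-cutoff* is a function $\psi$ supported in $B_{2L}\subset\mathbb R^d$ with $|\nabla^k\psi|\le CL^{-k}$ for $k\le5$. We write $\omega$ for any quantity of the form $CL^{-1/8}+C_L\eta$. It can be made arbitrarily small by choosing first $L$ and then $\eta$.

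**Lemma 3.** (a) If $\psi$ is an $L$-cutoff in a chart at $x$, then
$$[\psi\mathcal Lh-|D|^3(\psi h)]_\alpha(0)\le\omega[h]_{3+\alpha}(x).$$
(b) If $\psi_i$ are $L$-cutoffs in charts at $L$-separated points $x_i\in\Sigma$, and $u_i\in C^{3+\alpha}(\mathbb R^d)$, then
$$\Big\|\mathcal L\sum\psi_iu_i-\sum\psi_i|D|^3u_i\Big\|_\alpha\le\omega\sup_i\|u_i\|_{3+\alpha}.$$

*Proof.* We combine three estimates.

*Tail.* If $h=0$ on $\Sigma\cap B_L(x)$, then (6) gives $|\mathcal Lh|_{\alpha,x}\le CL^{-1/8}[h]_{3+\alpha}(x)$.

*Comparison.* If $h$ is supported in $B_{5L}$ in a chart, then
$$\|\mathcal Lh-|D|^3h\|_{C^\alpha(B_{5L})}\le C_L\eta\|h\|_{3+\alpha}.$$
The coefficients of $\Delta_\Sigma-\Delta$ are $O(\eta)$. So it suffices to compare $N(0)g$ with $|D|g$, for $g$ supported in $B_{5L}$ with $\|g\|_{1+\alpha}=1$.

The pressure $q$ with jump $g$ has finite energy. The flat pressure is $q^0_\mp=\pm a_\mp^{-1}e^{-|y_n||D|}g$. Its flux is $|D|g$, its gradient has $C^\alpha$ norm at most $C_L$ on each side, and $|\nabla q^0|\le C_L\langle y\rangle^{-n}$. Let $a^0$ be the flat coefficient.

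Pull $q$ back by $y\mapsto y+\chi(\eta y)u(y')e_n$, where $\chi\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/4}$. The resulting $\tilde q$ solves an equation with a uniformly elliptic matrix $A$, and $A-a^0I=O(\eta)$ in $C^1$ on each half of $B_{1/(4\eta)}$. The function $v=\tilde q-q^0$ has no jump, and
$$\operatorname{div}\big(A\nabla v+(A-a^0I)\nabla q^0\big)=0.$$
The energy estimate gives $\|\nabla v\|_2\le C_L(\eta+\eta^{n/2})\le C_L\eta$. Now (5) gives the comparison.

*Commutator.* For an $L$-cutoff $\psi$,
$$\||D|^3(\psi u)-\psi|D|^3u\|_\alpha\le CL^{-1}\log L\,\|u\|_{3+\alpha}.$$
Indeed, the commutator of $\Delta$ and $\psi$ has norm $O(1/L)$ from $C^{3+\alpha}$ to $C^{1+\alpha}$. With $\delta_zv=v-v(\cdot-z)$, we have
$$|D|(\psi v)-\psi|D|v=v|D|\psi-c_d\int\delta_z\psi\,\delta_zv\,|z|^{-d-1}dz .$$
It remains to use $\||D|\psi\|_\alpha\le C/L$, $\|\delta_z\psi\|_\alpha\le C\min(1,|z|/L)$ and $\|\delta_zv\|_\alpha\le C\min(1,|z|)\|v\|_{1+\alpha}$.

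For (a), take a cutoff $\chi_L$ equal to $1$ on $B_{4L}$ and supported in $B_{5L}$. The expression equals
$$\psi\mathcal L((1-\chi_L)h)+\psi(\mathcal L-|D|^3)(\chi_Lh)+\big(\psi|D|^3(\chi_Lh)-|D|^3(\psi\chi_Lh)\big).$$
Apply the three estimates in turn, using $\|\chi_Lh\|_{3+\alpha}\le CL^{3/4}[h]_{3+\alpha}(x)$.

For (b), fix $x\in\Sigma$. The tail estimate handles the sum over $|x_i-x|>4L$. At most $C$ indices remain, and the comparison and commutator estimates handle each of them. ∎

The flat equation $\partial_tu+|D|^3u=f$ has a kernel $k_t$ with
$$|\nabla^mk_t(z)|\le C_m\,t\,(t^{1/3}+|z|)^{-d-3-m}. \tag{11}$$
On frequencies $|\xi|\approx2^k$, the semigroup has $L^\infty$ operator norm at most $Ce^{-c8^kt}$. Duhamel's formula and the Littlewood–Paley description of Hölder spaces give $\|u\|_{X_T}\le C_T(\|u_0\|_{3+\alpha}+\|f\|_{Y_T})$. Apply this to the data cut off near a point, and apply (11) to the rest of the data. This gives
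$$\sup_t[u(t)]_{3+\alpha}\le C_T\big([u_0]_{3+\alpha}+\sup_t[f(t)]_\alpha\big). \tag{12}$$

For $\Lambda\ge2$, let $|g|^\Lambda_x$ be the supremum of $\|g(\Lambda\,\cdot)\|_{C^{3+\alpha}(B_8)}$ over the charts at $x$. Put
$$[g]^\Lambda(z)=\sup_{x\in\Sigma}\langle(z-x)/\Lambda\rangle^{-3/4}|g|_{3+\alpha,x}.$$
Then $[g]_{3+\alpha}\le[g]^\Lambda\le\Lambda^{3/4}[g]_{3+\alpha}$ and $[g]^\Lambda\le\|g\|_{3+\alpha}$.

**Proposition 4.** Let $\Lambda\ge2$, $\eta\le\eta(\Lambda)$ and $T\le3\Lambda^3$. For $h_0\in C^{3+\alpha}(\Sigma)$ and $f\in Y_T$, the problem $\partial_th+\mathcal Lh=f$, $h(0)=h_0$, has a unique solution in $X_T$, and
$$\sup_t[h(t)]_{3+\alpha}\le C_\Lambda\big([h_0]_{3+\alpha}+\sup_t[f(t)]_\alpha\big). \tag{13}$$
If $f=0$ and $T\ge\Lambda^3$, then, with $C$ **independent of $\Lambda$**,
$$|h(\Lambda^3)|^\Lambda_x\le C[h_0]^\Lambda(x). \tag{14}$$

*Proof.* Let $h\in X_T$ be a solution. Take $L\ge8\Lambda$ and an $L$-cutoff $\psi$ equal to $1$ on $B_L$ in a chart at $x$. Then $\psi h$ solves the flat equation with source $\psi f$ minus the expression in Lemma 3(a). It is given by Duhamel's formula, as the Fourier transform shows. So (12) yields
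$$\sup_t|h(t)|_{3+\alpha,x}\le C_\Lambda\Big([h_0]_{3+\alpha}+\sup_t[f]_\alpha+\omega\sup_t[h]_{3+\alpha}\Big)(x).$$
Pass to the envelope on the left and absorb the last term. This proves (13), and hence uniqueness.

Let $f=0$. By (11), the function $k_{\Lambda^3}*(\psi h_0)$ satisfies the bound in (14). The remainder contributes at most $C_\Lambda\omega[h_0]_{3+\alpha}(x)$, and we make $C_\Lambda\omega\le1$.

For existence, subtract $h_0$ to reduce to $h_0=0$. Take a maximal $L$-separated set $\{x_i\}\subset\Sigma$ and $L$-cutoffs with $\sum\psi_i^2=1$. Let $u_i$ solve the flat equation with source $\psi_if$ and zero initial value, and put $\mathcal Sf=\sum\psi_iu_i$. By Lemma 3(b), $(\partial_t+\mathcal L)\mathcal S-I$ has norm at most $C_\Lambda\omega\le1/2$ on $Y_T$. A Neumann series gives the solution. ∎

### 3.3. The nonlinear equation

**Lemma 5 (change of reference).** There is $c_1>0$ with the following property. Let $\Sigma,\Sigma'$ be the graphs of $u,u'$, with $C^8(B_8)$ norms at most $c_1$. Let $\|h\|_{C^{3+\alpha}(B_8)}\le c_1$. Over $B_4$, the normal graph of $h$ over $\Sigma$ is the normal graph over $\Sigma'$ of a function $\hat h$, and
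$$\|\hat h\|_{C^{3+\alpha}(B_4)}\le C\big(\|h\|_{C^{3+\alpha}(B_8)}+\|u-u'\|_{C^7(B_8)}\big).$$
If $h_1,h_2$ have $C^5(B_8)$ norms at most $c_1$, then
$$\|\hat h_1-\hat h_2\|_{C^{3+\alpha}(B_4)}\le C\|h_1-h_2\|_{C^{3+\alpha}(B_8)}.$$

*Proof.* Let $(p(y),k(y))\in\mathbb R^d\times\mathbb R$ be the tubular coordinates, relative to $\Sigma'$, of the point $(y,u(y))+h(y)\nu(y)$. The pair $(p,k)\in C^{3+\alpha}(B_7)$ depends Lipschitz continuously on $(h,u)\in C^{3+\alpha}\times C^7$. It equals $(\mathrm{id},0)$ when $h=0$ and $u=u'$. Hence $\hat h=k\circ p^{-1}$ exists and satisfies the first bound.

Under the $C^5$ hypothesis, $\hat h_2$ is bounded in $C^5$. The second bound then follows from
$$(\hat h_1-\hat h_2)\circ p_1=k_1-k_2+(p_2-p_1)\cdot\int_0^1\nabla\hat h_2\big(p_1+s(p_2-p_1)\big)\,ds.\qquad∎$$

**Proposition 6.** Let $\Lambda\ge2$ and $\eta\le\eta(\Lambda)$. There is $\delta=\delta(\Lambda)>0$ such that the following holds for all sufficiently small $\delta_1>0$, whenever $\|h_0\|_{3+\alpha}\le\delta_1$ and $\bar b\le\delta_1$.

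(i) For each $T\le3\Lambda^3$, equation (9) has exactly one solution with $h(0)=h_0$ and $\|h\|_{X_T}\le\delta$. It satisfies
$$\sup_t[h(t)]_{3+\alpha}\le C_\Lambda([h_0]_{3+\alpha}+b).$$
Two such solutions satisfy $\|h-h'\|_{X_T}\le C_\Lambda\|h_0-h_0'\|_{3+\alpha}$.

(ii) With $C$ independent of $\Lambda$,
$$|h(\Lambda^3)|^\Lambda_x\le C[h_0]^\Lambda(x)+C_\Lambda b(x),\qquad|(h-h')(\Lambda^3)|^\Lambda_x\le C\|h_0-h_0'\|_{3+\alpha}.$$

(iii) Near each time in $[1,2\Lambda^3]$, the space-time interface is real analytic, with radius and bounds depending only on $\Lambda,n,a_\pm$. Moreover $\|h(\Lambda^3)\|_5\le C_\Lambda\delta_1^{1/6}$.

*Proof.* For $(\tau,\lambda)\in\mathbb C\times\mathbb C^n$ with $|\tau-1|+|\lambda|<\delta_1$, consider
$$\partial_th=\tau\mathcal F(h)+\lambda\cdot\xi_h,\qquad h(0)=h_0. \tag{15}$$
Write it as $\partial_th+\mathcal Lh=Q(h)+(\tau-1)\mathcal F(h)+\lambda\cdot\xi_h$, and invert the left side by Proposition 4. By (10), the resulting map has Lipschitz constant at most $C_\Lambda(\delta+\delta_1)$ on the complex $\delta$-ball of $X_T$. Its value at $0$ has norm at most $C_\Lambda\delta_1$. It is therefore a contraction of that ball if $\delta_1\ll\delta\ll1$. Its fixed point $h^{\tau,\lambda}$ is holomorphic in $(\tau,\lambda)$.

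Take $(\tau,\lambda)=(1,0)$. Then $\|h\|_{X_T}\le C_\Lambda\delta_1$, and (i) follows from (10) and (13) by absorption.

For (ii), split $h$ into the solution of the homogeneous linear equation and the response to $Q(h)$. The first part obeys (14). The second has envelope at most $C_\Lambda(b+\delta_1[h_0]_{3+\alpha})$. For a difference of two solutions, the second part has norm at most $C_\Lambda\delta_1\|h_0-h_0'\|_{3+\alpha}$. Since $|g|^\Lambda_x\le C_\Lambda[g]_{3+\alpha}(x)$, taking $\delta_1$ small proves (ii).

For (iii), let $\Gamma(t)$ be the interface of $h$, and let $(\tau,\lambda)$ be real. By Lemma 5, the surfaces $\Gamma(\tau t)+t\lambda$, $0\le t\le2\Lambda^3$, are normal graphs over $\Sigma$ with height in the $\delta$-ball. They solve (15), because adding a constant to the pressure jump does not change the velocity. So their height is $h^{\tau,\lambda}$.

Fix $x\in\Sigma$ and $s\in[1,2\Lambda^3]$. For $t$ near $s$ and small $z\in T_x\Sigma$, it follows that
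$$x+z+h^{t/s,\,-z/s}(s,x)\,\nu(x)\in\Gamma(t).$$
This represents $\Gamma(t)$ as a graph over $T_x\Sigma$. The graph function is holomorphic in $(t,z)$ and bounded by $\delta$ on a polydisc of fixed size. In particular $\|h(\Lambda^3)\|_6\le C_\Lambda$. Interpolating with $\|h(\Lambda^3)\|_0\le C_\Lambda\delta_1$ finishes the proof. ∎

## 4. Proof of Theorem A

The constants are chosen in the order $\Lambda,\eta,\delta,\delta_1,\varepsilon_*$. We write $C'$ for constants that may also depend on $\Lambda$ and $\eta$. We carry out the construction for all $\varepsilon\le\varepsilon_*$ and choose $\varepsilon_0$ at the end.

Put $L_*=10\Lambda/\eta$, $\beta=\beta_{\Gamma_0}$, and
$$\ell_j=\Lambda^j,\qquad t_j=\frac{\ell_j^3}{1-\Lambda^{-3}},\qquad\kappa(x,r)=\beta(x,r)+|\Theta|\,r\sup_{z\in\Gamma_0\cap B_r(x)}|z_n| .$$
Note that $t_{j+1}-t_j=\Lambda^3\ell_j^3$. When length is measured in units $\ell_j$ and time in units $\ell_j^3$, the constant $\Theta$ becomes $\theta_j=\Theta\ell_j^2$.

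### 4.1. Reference sets

Let $\rho\ge0$ be a radial mollifier that is positive exactly on $B_1$. Define
$$G_j=\{\rho_{\ell_j}*1_{\Omega_0}>1/2\},\qquad\Sigma_j=\partial G_j.$$
Both $\Sigma_j$ and $G_j\triangle\Omega_0$ lie within distance $\ell_j$ of $\Gamma_0$.

Let $x\in\Gamma_0$ and $L_*\ell_j\le r_0$. Use coordinates centred at $x$, in units $\ell_j$, whose last axis is the vector given by (F1) at scale $L_*\ell_j$. We claim:
$$\text{In }Z_{L_*/2},\ G_j\text{ and }G_{j+1}\text{ are subgraphs of functions with }C^8\text{ norms at most }C'\beta(x,L_*\ell_j). \tag{16}$$
Indeed, in $B_{L_*}$ the function $1_{\Omega_0}$ differs from $1_{\{y_n<0\}}$ only on a slab of half-width $L_*\beta$. Their mollifications therefore differ by at most $C'\beta$ in $C^9(Z_{L_*/2})$. The mollified half-space is a nonincreasing function of $y_n$, with value $1/2$ and negative derivative at $0$. The implicit function theorem gives (16).

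It follows that $\ell_j^{-1}G_j$ satisfies (R1) if $\varepsilon_*$ is small. By (F3), $D(G_j,\Omega_0)\le C'\varepsilon\ell_j$. By (F2), $G_j$ is $\eta$-flat at all scales in $[\ell_j,r_0/2]$. In case (G) this gives (R2).

In case (L), we also have $\beta_{\Sigma_j}(\cdot,r)\le\eta$ for $r\ge2(M+r_0)/\eta$. So the number of exceptional dyadic scales is bounded independently of $j$, and each of them has index greater than $\log_2(r_0/2\ell_j)$. Hence (R2) holds when $\ell_j$ is small. The same argument shows that $\ell_j^{-1}\Gamma_0$ satisfies (R2).

Choose $j_0$ such that, for all $j\le j_0$, these conclusions hold, $|\theta_j|\le\varepsilon$, and $\kappa(x,r)\le2\varepsilon$ for $r\le L_*\ell_j$. Put $T=t_{j_0}$. In case (G) take $j_0=\infty$.

Let $b_j$ be the function $b$ of Section 3.1 for the set $\ell_j^{-1}G_j$ and the constant $\theta_j$. Then (16) gives
$$b_j(x/\ell_j)\le C'\kappa_j(x),\qquad \kappa_j(x):=\sup_{y\in\Gamma_0}\langle(x-y)/\ell_j\rangle^{-3/4}\kappa(y,L_*\ell_j)\le2\varepsilon .$$
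For the gravity term we used that $x_n$ is affine on the plane in (16), so its supremum on a ball of that plane controls its gradient there.

### 4.2. The contraction between scales

Let $\mathcal B_j$ be the closed $\delta_1$-ball of real functions in $C^{3+\alpha}(\ell_j^{-1}\Sigma_j)$. Given $h\in\mathcal B_j$, solve (9) with initial value $h$ up to time $\Lambda^3$. Shrink the resulting set by the factor $\Lambda$, and write it as a normal graph over $\ell_{j+1}^{-1}G_{j+1}$. Call the new height $\Psi_jh$.

This is possible by (16) and Lemma 5. The height to which that lemma is applied is $\Lambda^{-1}h(\Lambda^3,\Lambda\,\cdot)$. By Proposition 6(iii), its $C^5$ norm is at most $c_1$ when $\delta_1$ is small. Lemma 5 and Proposition 6(ii) now give
$$\|\Psi_jh-\Psi_jh'\|_{3+\alpha}\le C\Lambda^{-1}\|h-h'\|_{3+\alpha}, \tag{17}$$
$$\begin{aligned}[\Psi_jh]_{3+\alpha}(x/\ell_{j+1})&\le C\Lambda^{-1}[h]^\Lambda(x/\ell_j)+C'\kappa_j(x)\\&\le C\Lambda^{-1/4}[h]_{3+\alpha}(x/\ell_j)+C'\kappa_j(x).\end{aligned} \tag{18}$$
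Here $C$ is independent of $\Lambda$. We fix $\Lambda$ so large that
$$C\Lambda^{-1}\le\min(\tfrac12,\Lambda^{-\vartheta}),\qquad C\Lambda^{-1/4}\le\tfrac12\Lambda^{-1/8}.$$

For small $\varepsilon_*$, each $\Psi_j$ is then a $\frac12$-contraction from $\mathcal B_j$ into $\mathcal B_{j+1}$. Consequently there is **exactly one** sequence $h_j\in\mathcal B_j$, $j\le j_0$, with $h_{j+1}=\Psi_jh_j$. It is given by
$$h_j=\lim_{i\to-\infty}\Psi_{j-1}\circ\dots\circ\Psi_i(0).$$
Iterating (18) gives $[h_j]_{3+\alpha}(x/\ell_j)+\kappa_j(x)\le C'\beta^*(x,\ell_j)\le C'\varepsilon$, where
$$\beta^*(x,\ell):=\sup_{y\in\Gamma_0,\ 0<r\le L_*\ell}\Big(\frac r\ell\Big)^{1/8}\Big\langle\frac{x-y}\ell\Big\rangle^{-3/4}\kappa(y,r). \tag{19}$$

### 4.3. Existence and (a)

On $[t_j,t_{j+1}]$, define $\Omega(t)$ by the solution of (9) with initial value $h_j$, returned to the original units. These pieces match at the times $t_j$. The construction does not depend on the values of $\varepsilon,r_0,M$, except through the length of the time interval.

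Continue the solution of step $j-1$ up to time $t_j+\ell_j^3$. By Lemma 5, on $[t_j,t_j+\ell_j^3]$ it is a normal graph over $G_j$ with rescaled height of norm at most $C'\varepsilon$. By Proposition 6(i), it agrees there with the solution of step $j$. So Proposition 6(iii) applies near every $t\in(0,T)$. This gives analyticity, uniform smoothness, and the bounds on $\nabla^k\mathrm{II}$.

Next combine Proposition 6(i), (16), and Lemma 5 with $u'=0$. We obtain the following statement.

**Local estimate.** *Let $t\in[t_j,t_{j+1}]$, $\ell=\ell_j$ and $x\in\Gamma_0$. There are Euclidean coordinates centred at $x$ in which $\Omega(t)\cap Z_{2\ell}$ is the subgraph of a function $v$, and*
$$\Gamma_0\cap Z_{2\ell}\subset\{|y_n|\le C'\beta^*(x,\ell)\,\ell\},\qquad|\nabla^kv|\le C'\beta^*(x,\ell)\,\ell^{1-k}\quad(0\le k\le3). \tag{20}$$

Since $\Omega(t)$ is a normal graph of height at most $C'\varepsilon\ell$ over $G_j$, we have $D(\Omega(t),\Omega_0)\le C'\varepsilon\ell$. The curvature bound and the flatness at scales $r\le\ell$ follow from (20). Flatness at scales in $[\ell,r_0/2]$ follows from (F2). This proves (a).

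### 4.4. Stability

Assume $0<D_0<\infty$, and let $i$ be the least integer with $D_0\le\varepsilon\ell_i$. Then $\varepsilon\ell_i\le\Lambda D_0$. For $t\le t_i$, part (a) gives $D(\Omega(t),\Omega'(t))\le C'D_0$.

For $j\ge i$, the proof of (16) applies to $\Omega_0'$ in the coordinates chosen for $\Omega_0$, with the bound $C'\varepsilon$. By Lemma 5, on $[t_j,t_{j+1}]$ the set $\Omega'(t)$ is a normal graph over $G_j$ with rescaled height of norm at most $C'\varepsilon$. By Proposition 6(i), its heights $h_j'$ at the times $t_j$ satisfy $h'_{j+1}=\Psi_jh'_j$.

Now (17) gives $\|h_j-h_j'\|_{3+\alpha}\le C'\varepsilon\Lambda^{-\vartheta(j-i)}$. For $t\in[t_j,t_{j+1}]$, Proposition 6(i) and (F3) yield
$$D(\Omega(t),\Omega'(t))\le C'(\varepsilon\ell_i)^\vartheta(\varepsilon\ell_j)^{1-\vartheta}\le C'D_0^\vartheta\,t^{(1-\vartheta)/3}.$$
This proves (c).

Fix $C_0\ge3$ such that (a) and (c) hold for all $\varepsilon\le\varepsilon_*$, and put $\varepsilon_0=\varepsilon_*/C_0^2$.

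### 4.5. Uniqueness

First suppose that $\tilde\Omega$ is smooth up to $t=0$, and that $\Omega_0=\tilde\Omega(0)$ satisfies (L) or (G) with $\varepsilon_*$. Then $\beta(x,r)=O(r)$ uniformly in $x$. Let $j\to-\infty$. In the coordinates of (16), the surfaces $\Sigma_j$ and $\tilde\Gamma(t)$, $0\le t\le t_{j+1}$, are graphs with $C^8$ norms $O(\ell_j)$.

By Lemma 5 and Proposition 6(i), for all sufficiently negative $j$ the heights of $\tilde\Omega(t_j)$ lie in $\mathcal B_j$ and form an orbit of the maps $\Psi_j$. This orbit is unique, so $\tilde\Omega$ equals the constructed solution for small times.

We can repeat this argument at later times and use $D$-continuity. Hence two smooth solutions that agree at one time agree afterwards, provided that each time slice of one of them satisfies (L) or (G) with $\varepsilon_*$.

Now let $\tilde\Omega$ be as in (b). For large $k$, the sets $\tilde\Omega(s_k)$ and $\Omega_0$ satisfy a common hypothesis with flatness $C_0\varepsilon_0$. In case (L) the other parameters are $\min(r_0,r_1)$ and $M+1$. In case (G), flatness at scales $r\ge r_1$ follows from (F2).

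Let $\Omega_k(t)$ be the solution constructed from $\tilde\Omega(s_k)$. These solutions exist on a common interval, and their slices have flatness $C_0^2\varepsilon_0=\varepsilon_*$. By the preceding paragraphs, $\Omega_k(t)=\tilde\Omega(s_k+t)$. By (c), $\Omega_k(t)\to\Omega(t)$. So $\tilde\Omega=\Omega$ for small times, and therefore on their whole common interval. ∎

## 5. Proof of Theorem B

Fix $\vartheta=1/2$ and write $C$ for $C'$. Put $M=\|f_0\|_\infty$, $X=(x,f_0(x))$, $Y=(y,f_0(y))$, and
$$m(x,r)=\nabla(\rho_r*f_0)(x),\qquad K(x,r)=\sqrt{1+|m(x,r)|^2}.$$
Since $\rho$ is even, (4) gives $|f_0-\rho_r*f_0|\le C\varepsilon r$ and $|\nabla^2(\rho_r*f_0)|\le C\varepsilon/r$ for $r\le r_0$. Hence
$$|f_0(y)-f_0(x)-m(x,r)\cdot(y-x)|\le C\varepsilon r\qquad(|y-x|\le20r). \tag{21}$$
Distance to this plane is vertical distance divided by $K(x,r)$. So (3) holds at $X$ with constant $C\varepsilon/K(x,r)$, and Theorem A applies.

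Below, $t\in[t_j,t_{j+1}]$ and $\ell=\ell_j$. We decrease $T$, depending only on $\varepsilon,r_0,M,\Theta$, so that $\ell$ is as small as needed.

By (21), $m$ changes by at most $C\varepsilon$ when the scale doubles or the point moves by one scale. Chaining gives
$$|K(x,r)-K(y,r')|\le C\varepsilon\log\frac{2R^2}{rr'},\qquad R=\max(r,r',|x-y|)\le r_0. \tag{22}$$
Also $K(x,r)\le1+CM/r$. Using this at $r=r_0$ together with (22), we get $K(x,\ell)\le\log(1/\ell)$ for small $\ell$.

For all $x,y$ and $r\le L_*\ell$, it follows that
$$K(x,\ell)\le CK(y,r)\Big(\frac\ell r\Big\langle\frac{x-y}\ell\Big\rangle\Big)^{1/32}. \tag{23}$$
For $|x-y|\le r_0$ this comes from (22). Otherwise it comes from $\log(1/\ell)\le(r_0/\ell)^{1/32}$.

Insert (23) and $\beta(Y,r)\le C\varepsilon/K(y,r)$ into (19). With $K=K(x,\ell)$, this gives
$$\beta^*(X,\ell)\le C\varepsilon/K+C|\Theta|M\ell\le C\varepsilon/K .$$
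Thus the plane in (20) and the plane in (21), with $r=\ell$, both approximate $\Gamma_0$ in $B_\ell(X)$ to within $C\varepsilon\ell/K$. Their oriented normals differ by at most $C\varepsilon/K$. By (20), on $\Gamma(t)\cap Z_{2\ell}$ we have
$$\Big|\nu-\frac{(-m(x,\ell),1)}K\Big|\le\frac{C\varepsilon}K,\qquad\text{and hence}\qquad\frac1{2K}\le\nu_n\le\frac2K , \tag{24}$$
if $\varepsilon_1$ is small.

These pieces cover $\Gamma(t)$, so $\nu_n>0$ everywhere. Each vertical line lies in $\Omega(t)$ far below and outside it far above. It therefore crosses $\Gamma(t)$ exactly once. So $\Omega(t)$ is the subgraph of a real analytic function $f$, with $|\nabla f|\le2\log(1/\ell)$. Theorem A(a) then gives $\|f(t)-f_0\|_\infty\le C\ell\log(1/\ell)\to0$.

Finally, let $f_0\in BUC^1$. Then $K$ is bounded, $m(\cdot,\ell)\to\nabla f_0$ uniformly, and $\varepsilon$ in (24) can be taken arbitrarily small as $t\to0$. Hence $\nabla f(t)\to\nabla f_0$ uniformly. ∎

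## 6. Proof of Theorem C

The argument uses the relation between $H^{3/2}$ regularity and square sums of $\beta$-numbers, in the spirit of Dorronsoro [Do]. We prove the estimates we need. Put
$$W(r)=\iint_{|x-y|\le r}\frac{|f_0'(x)-f_0'(y)|^2}{|x-y|^2}\,dx\,dy .$$
Then $W(r)\to0$ as $r\to0$, uniformly on compact subsets of $H^{3/2}$. By Cauchy–Schwarz, the left side of (4) is at most $C|z|W(2|z|)^{1/2}$. So Theorem B applies, with the same $\varepsilon,r_0,M,T$ for all data near $f_0$.

The same observation shows that any smooth solution in $C([0,T];H^{3/2})$ satisfies the hypothesis of Theorem A(b). This proves uniqueness. It remains to prove the statements about the $H^{3/2}$ norm.

**Step 1: a square sum.** For a dyadic interval $J$, put
$$o(J)^2=|J|^{-2}\iint_{3J\times3J}|f_0'(x)-f_0'(y)|^2\,dx\,dy .$$
The sum of $|J|^{-2}$ over those $J$ with $x,y\in3J$ is at most $C|x-y|^{-2}$. Hence
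$$\sum_{|J|\le r}o(J)^2\le CW(3r).$$

For $r\le L_*\ell$, let $J=J(y,r)$ be the dyadic interval containing $y$ with $3r\le K(y,r)|J|<6r$. By (21), the set $\Gamma_0\cap B_r(Y)$ lies over $3J$, and the graph over $J$ has diameter at most $Cr$.

Let $m_J$ be the mean of $f_0'$ on $3J$. By (21), $|m_J-m(y,|J|)|\le C\varepsilon$. By (22), it follows that $(1+m_J^2)^{1/2}\ge K(y,r)/2$. On $3J$, the function $f_0$ differs from the line through $Y$ of slope $m_J$ by at most $C|J|o(J)$. Therefore
$$\beta(Y,r)\le C\,o(J(y,r))/K(y,r)^2. \tag{25}$$

Let $\{X_i=(x_i,f_0(x_i))\}$ be a maximal $\ell/100$-separated subset of $\Gamma_0$. Put $K_i=K(x_i,\ell)$ and $A_i=K_i^2\beta^*(X_i,\ell)$. By (19), (23) and (25),
$$A_i\le C\sup_{y,\ r\le L_*\ell}\Big\langle\frac{X_i-Y}\ell\Big\rangle^{-11/16}\Big(o(J(y,r))+|\Theta|\,\ell\log^2(1/\ell)\,|f_0(y)|\Big). \tag{26}$$
Since $11/8>1+\gamma$, Lemma 1(i) applied to $\ell^{-1}\Gamma_0$ gives
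$$\sum_i\langle(X_i-Y)/\ell\rangle^{-11/8}\le C.$$

We square (26), bound the supremum by a sum, and sum over $i$.

* For the first term, group the pairs $(y,r)$ according to $J(y,r)$. The points $Y$ in one group are within $C\ell$ of each other, and $|J|\le C\ell$.
* For the second term, group the points $Y$ according to the nearest $X_k$, and use
$$\sup_{|y-x_k|\le\ell}f_0(y)^2\le C\ell^{-1}\int_{|y-x_k|\le\ell}(f_0^2+f_0'^2).$$
By (21), the graph over such an interval has diameter at most $C\ell\log(1/\ell)$. So these intervals overlap at most $C\log^2(1/\ell)$ times.

We obtain
$$\sum_iA_i^2\le CW(C\ell)+C\Theta^2\ell\log^6(1/\ell)\|f_0\|_{H^1}^2=:\mu(\ell). \tag{27}$$

If we sum only over $|x_i|>2R$, the same calculation gives these integrals restricted to $|y|>R/2$, plus $O(R^{-5/16})$. Thus the tails of the sum tend to $0$, uniformly for $f_0$ in compact subsets of $H^{3/2}$.

**Step 2: the Sobolev norm.** Put $r_i=\ell/(10K_i)$ and $I_i=(x_i-r_i,x_i+r_i)$. By (21), the intervals $\frac12I_i$ cover $\mathbb R$, and the graph of $f_0$ over $I_i$ lies in $B_{\ell/5}(X_i)$. So the $I_i$ have bounded overlap. By (22), overlapping intervals have comparable lengths. Take a partition of unity $\varphi_i\in C_c^\infty(\frac34I_i)$ with $|\varphi_i^{(k)}|\le C_kr_i^{-k}$.

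Let $g=f(t)-f_0$. By (24), the arc of $\Gamma(t)$ described in (20) at $X_i$ contains the whole graph of $f(t)$ over $I_i$. Converting distances to vertical distances costs a factor $CK_i$. Converting curvature to $f_{xx}$ costs a factor $CK_i^3$. So (20) gives
$$|g|\le CA_ir_i,\qquad|f_{xx}(t)|\le CA_i/r_i\qquad\text{on }I_i. \tag{28}$$
By scaling from a unit interval,
$$\begin{aligned}\|\varphi_ig\|_{\dot H^{3/2}}^2&\le Cr_i^{-2}\|g\|_{L^\infty(I_i)}^2+C\iint_{I_i\times I_i}\frac{|g'(x)-g'(y)|^2}{|x-y|^2}\\&\le CA_i^2+C\iint_{I_i\times I_i}\frac{|f_0'(x)-f_0'(y)|^2}{|x-y|^2}.\end{aligned}$$
Bounded overlap and the double-integral formula for the seminorm give $\|g\|^2_{\dot H^{3/2}}\le C\sum_i\|\varphi_ig\|^2_{\dot H^{3/2}}$. Also $\|g\|_2^2\le C\sum_iA_i^2r_i^3$. Hence
$$\|f(t)-f_0\|_{\dot H^{3/2}}^2\le C\mu(\ell),\qquad\|f(t)-f_0\|_2^2\le C\ell^3\mu(\ell). \tag{29}$$
Both bounds tend to $0$ as $t\to0$, uniformly on compact sets of data.

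**Step 3: continuity.** Let $t$ range over a compact subset of $(0,T]$ and $f_0$ over a compact set of data. The slopes are uniformly bounded. So Theorem A(a) and (c) show that $(t,f_0)\mapsto f(t)$ is continuous into $L^\infty$. By (28) and the last statement of Step 1, the $L^2$ tails of $f(t)$ are uniformly small. The map is therefore continuous into $L^2$.

By (27) and (28), $f(t)$ is uniformly bounded in $H^2$. Interpolation gives continuity into $H^{3/2}$. Together with (29), this proves that $f\in C([0,T];H^{3/2})$ and that $f$ depends continuously on $f_0$.

**Step 4: small data.** If $\Theta=0$ and $\|f_0\|_{\dot H^{3/2}}$ is small, then (4) holds with $r_0=\infty$, and we are in case (G). In the proofs of (23)–(29), smallness of $\ell$ was needed only for the gravity term and for distances beyond $r_0$. These estimates now hold for every $\ell$, with $\mu(\ell)\le C\|f_0\|^2_{\dot H^{3/2}}$. The slope bound needed in Step 3 follows from $K\le1+CM/\ell$. This proves the global statement. ∎

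**Relation to [Ma].** For $t>0$, the solutions of [Ma, Theorem 1.1] are smooth solutions in our sense. Their velocity is bounded and is a Biot–Savart integral with $L^2$ density. It is therefore $O(|x_2|^{-1/2})$, and (2) holds. By Theorem C these solutions coincide with ours.

Conversely, the case $k=3$ of (20), together with (27), gives $f\in L^\infty_{\rm loc}((0,T];H^3)$. By uniqueness and the continuation criterion of [Ma, Theorem 1.1], our $H^{3/2}$ solution solves the contour equation of [Ma] for $t>0$.
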